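\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,booktabs,braket}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\Ff}{{\mathbb F}}
\newcommand{\Rr}{{\mathbb R}}
\newcommand{\Ee}{{\mathbb E}}
\newcommand{\Sg}{{\mathfrak S}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}

\begin{document}
\title{Quantum Locally Correctable and Decodable Codes from Coherent Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A quantum locally recoverable code repairs one lost qudit from a few others. Local repair and local decoding after a constant fraction of errors are regarded as impossible because of no-cloning. We show that both become possible if the decoder may query in superposition and may make a small error. For every $\delta<1/2$ and every rate below $1-2\delta$, we construct randomized quantum codes on $n$ nodes with the following property. After an unbounded adversary corrupts $\delta n$ adaptively chosen nodes, any logical qubit can be read or overwritten, and any node can be repaired, with inverse-polynomial error. This takes $O(\log n)$ queries for nodes of polynomially many qubits, and polylogarithmically many queries for nodes of constant size. The decoder needs no shared key or entanglement. We prove that both the rate and the logarithmic locality are optimal. We also obtain asymptotically good qubit codes with polylogarithmic locality.
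\end{abstract}

\section{Introduction}\label{sec:intro}

A classical locally recoverable code (LRC) rebuilds one lost symbol from a few other symbols \cite{GHSY}. The guarantee disappears when some of those other symbols are damaged too. Two stronger notions remove this weakness. After a constant fraction of a codeword has been corrupted, a \emph{locally correctable code} (LCC) still recovers any code symbol with few queries, and a \emph{locally decodable code} (LDC) does the same for any message symbol \cite{KT,KMRS}. The number of queries is called the \emph{locality}.

\subsection{Locality in Quantum Codes}

Golowich and Guruswami introduced quantum LRCs in \cite{GG}, both for quantum data storage and as a step towards stronger forms of locality. Luo, Chen, Ezerman, and Ling then bounded the parameters of CSS quantum LRCs and gave the first optimal families \cite{LCEL}. Later work treats impure codes \cite{GHMM}, several erasures in a recovery set \cite{MS}, hierarchical locality \cite{GKT}, intersecting recovery sets \cite{BGL}, and entanglement assistance \cite{KMS}.

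For unassisted codes, this line of work faces a barrier. It was proved in \cite{GG} that a qudit with two disjoint recovery sets is unentangled with the rest of the code and carries no information. Moreover, a set of qudits smaller than the minimum distance reveals nothing about the message. Quantum LCCs and LDCs are therefore considered impossible. The reason is simple: an adversary who can run the local decoder can steal its output, and a quantum state cannot be recovered twice. The quantum variants of LDCs in \cite{KdW,BdW} avoid this issue because their messages are classical.

This argument leaves one opening. In the standard model of quantum query complexity, the address of a query may be in superposition. An adversary who corrupts a set of $\delta n$ positions, even an adaptively chosen one, need not be able to imitate a few such \emph{coherent} queries. We show that this is enough to obtain quantum LCCs and LDCs. To our knowledge, they are the first such codes for quantum messages.

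\subsection{Our Contributions}

A code has $n$ nodes of $s$ qubits each. The adversary is computationally unbounded, knows the code, and may choose each node to corrupt after measuring the earlier ones. As is usual in approximate quantum error correction \cite{CGS,BGG}, it has no access to the nodes that it does not corrupt. The encoder may use private randomness, which the decoder does not receive.

\begin{enumerate}
\item We prove that \textbf{quantum LCCs and LDCs exist at every rate $R<1-2\delta$}, where $\delta$ is the fraction of corrupted nodes (Theorem \ref{thm:main}). The error is $n^{-a}$ for any fixed $a$. The locality is $O(\log n)$ for large nodes and polylogarithmic for nodes of constant size. The decoder leaves the rest of the memory undisturbed, so it can be used repeatedly for reading and writing. For local decoding, the code can be taken to be an ordinary subspace.

\item We prove \textbf{matching bounds}. A quantum LCC or LDC with constant rate, constant $\delta$, and inverse-polynomial error has locality $\Omega(\log n)$, whatever its node size (Theorem \ref{thm:locality}). The rate of a quantum LDC with vanishing error is at most $1-2\delta+o(1)$ (Proposition \ref{prop:rate}). Theorem \ref{thm:locality} also shows that coherent queries and a nonzero error are both necessary.

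\item We obtain \textbf{asymptotically good qubit codes}, of any rate below $1$, that are locally correctable and decodable with polylogarithmic locality (Corollary \ref{cor:qubit}).
\end{enumerate}

Table \ref{table} collects the parameters. The codes are obtained by the probabilistic method, and we bound the number of queries rather than the running time.

\begin{table}[!htbp]
\caption{Quantum LCCs and LDCs of length $n$ with $\lfloor\delta n\rfloor$ corrupted nodes and error $n^{-a}$}
\label{table}
\renewcommand{\arraystretch}{1.2}
\centering
\begin{tabular}{cllll}
\toprule
No. & Qubits per node & Rate & Locality & References\\ \midrule
$1$ & $n^{\Omega(1)}\le s\le n$ & any $R<1-2\delta$ & $\Theta(\log n)$ & Theorems \ref{thm:locality} and \ref{thm:main}\\
$2$ & $\log^{19}n\le s\le n$ & any $R<1-2\delta$ & $O(\log^2n/\log s)$ & Theorem \ref{thm:main}\\
$3$ & $s=O(1)$ & any $R<1-2\delta$ & $O(\log^{17}n)$ & Theorem \ref{thm:main}\\
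$4$ & $s=1$ & any $R<1$, for some $\delta>0$ & $O(\log^{17}n)$ & Corollary \ref{cor:qubit}\\
\bottomrule
\end{tabular}
\end{table}

The construction splits the nodes into short blocks according to a random key. The key is stored in the same nodes, in such a way that a few coherent queries find it while the contents of $\delta n$ nodes say almost nothing about it.

Several ideas are borrowed. Secret blocks come from the private LDCs of Ostrovsky, Pandey, and Sahai \cite{OPS}. Blocki, Kulkarni, and Zhou hid the key of such a classical code from a resource-bounded channel \cite{BKZ}. Keyed quantum codes, and the sharing of a key among the nodes, appear in \cite{CGS,LS,BGG}. In particular, Bergamaschi, Golowich, and Gunn reached the rate $1-2\delta$ without locality \cite{BGG}. Our way of hiding the key is modelled on $k$-fold Forrelation \cite{AA} and on Tal's variant with a random orthogonal matrix \cite{Tal}. The separations in \cite{BS,SSW} have a quantum advantage that decays exponentially in $k$, which is too weak for our purpose. We use a chain of random permutations that loses almost no amplitude, and we analyze it by hypercontractivity. We then distribute it by combining robust secret sharing \cite{CDFPW,CDDFS} with distance amplification \cite{AEL,KMRS}.

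Section \ref{sec:pre} sets up the model. Section \ref{sec:bound} proves the bounds and Section \ref{sec:codes} gives the construction. Section \ref{sec:con} lists open questions.

\section{Preliminaries}\label{sec:pre}

We write $[n]=\{1,\ldots,n\}$. Logarithms are to base $2$, and $H_2$ is the binary entropy function. For a string $y$, we denote by $y_S$ its restriction to $S$, and by $y[S\gets z]$ the result of overwriting this restriction with $z$. Pauli operators are counted up to phase.

\subsection{Codes, Attacks, and Queries}

A \emph{code} consists of a random \emph{seed} $\omega$, drawn from a finite set, and an isometry $V_\omega$ for each seed. The isometry maps $k$ message qubits into $n$ \emph{nodes} of $s$ qubits each. The \emph{rate} is $k/(ns)$. Neither the adversary nor the decoder is given the seed. A \emph{subspace code} is a code with only one seed.

\begin{defn}\label{def:attack}
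A \emph{$t$-attack} is a channel on the nodes and an arbitrary finite-dimensional register $W$ that has Kraus operators $A_h$ with the following property. Each $A_h$ acts as the identity on the nodes outside some set $S_h$ with $|S_h|\le t$.
\end{defn}

This covers an adversary who takes over $t$ nodes one at a time, applies any joint operation to what it holds, and picks each node according to earlier measurement outcomes.

\begin{defn}\label{def:query}
A \emph{decoder} has private registers, among them an address, an $s$-qubit buffer, and a \emph{port}. A \emph{query} is the unitary
\[
O=\sum_{j=0}^n\ket{j}\!\bra{j}\otimes{\rm SWAP}_j,
\]
where ${\rm SWAP}_j$ exchanges the buffer with node $j$ and ${\rm SWAP}_0=I$. An \emph{$r$-query decoder} interleaves $r$ queries with unitaries on its private registers. All of these registers except the port start in $\ket0$ and are discarded at the end. The decoder is \emph{classically addressed} if it measures the address before each query.
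\end{defn}

The operator $O$ is the usual quantum random access gate \cite{Amb}. The \emph{distance} between two states $\rho_\omega$ and $\rho'_\omega$ that depend on the seed is $\Ee_\omega\frac12\|\rho_\omega-\rho'_\omega\|_1$.

\begin{defn}\label{def:local}
In the \emph{real experiment}, we encode, apply an attack, and run a decoder. The \emph{error} of the decoder is the distance between the final states of the nodes, the port, and $W$ in the real experiment and in an \emph{ideal experiment}, which is one of the following.
\begin{enumerate}[(i)]
\item \emph{Decoding qubit $i$.} The port is one qubit in an arbitrary state. Exchange it with message qubit $i$, encode, and apply the attack.
\item \emph{Correcting node $j$.} The port consists of $s$ qubits in the state $\ket0$. Encode, move the content of node $j$ into the port, fill node $j$ with a dummy state $\sigma_{\omega,j}$, and apply the attack. The dummy state depends only on $\omega$ and $j$.
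\end{enumerate}
A code is a \emph{$(t,r,\eps)$ quantum LDC} if each $i\in[k]$ has an $r$-query decoder for {\rm (i)} whose error is at most $\eps$, for every $t$-attack and every joint initial state of the message, the port, and $W$. It is a \emph{$(t,r,\eps)$ quantum LCC} if the same holds for {\rm (ii)} and each $j\in[n]$.
\end{defn}

In words, the decoder acts as if it had reached its target before the adversary did. Since (i) controls the entire final state, $m$ successive reads or writes after an attack have total error at most $m\eps$.

To compare (ii) with local recovery, consider the attack that moves a set of $t$ nodes, including node $j$, into $W$. The decoder has no access to these nodes. Nevertheless, its port and the other $n-1$ original nodes must together form the original code state, up to distance $\eps$. This is the kind of recovery that \cite{GG} rules out for exact codes with classical addresses.

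\subsection{Two Probabilistic Tools}

We use Hoeffding's inequality \cite{Hoe} in the following form. The mean of $m$ samples from $\{0,1\}$, drawn independently or without replacement, exceeds its expectation by $x$ with probability at most $e^{-2x^2m}$. We also use Gaussian hypercontractivity.

\begin{prop}[Nelson \cite{Nel}]\label{prop:nelson}
Let $X$ and $Y$ be jointly Gaussian vectors, each with mean zero and identity covariance. Suppose that $\Ee\,XY^\top$ has operator norm at most $\rho$, where $0<\rho<1$. If $p>1$ and $q-1=(p-1)/\rho^2$, then $\|\Ee[f(X)\mid Y]\|_q\le\|f(X)\|_p$ for every bounded measurable $f$.
\end{prop}

\section{Bounds on Quantum Locally Correctable and Decodable Codes}\label{sec:bound}

In this section, we bound the locality and the rate. The first step uses the polynomial method \cite{BBCMW}. It shows that a decoder with very small error must also resist an adversary who makes coherent queries.

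\begin{lem}\label{lem:extrapolate}
Let $0<2r<t\le n$. Suppose that a decoder has error at most $\eps$ against all $t$-attacks. Consider an adversary who possibly resets one fixed node to $\ket0$ and then runs an $r$-query decoder whose registers lie in $W$. The error against this adversary is at most
\begin{equation}\label{eq:epsprime}
\eps'=\eps\left(\frac{4en}{t-1}\right)^{2r}.
\end{equation}
\end{lem}

\begin{IEEEproof}
For $S\subseteq[n]$, modify each query of the adversary so that it acts as the identity on addresses outside $S$. Let $F(S)$ be the direct sum over $\omega$ of $\frac12\Pr(\omega)$ times the difference between the real and ideal final states. The error against the modified adversary is $\|F(S)\|_1$. It is at most $\eps$ when $|S|\le t-1$.

A modified query is an affine function of the indicator vector of $S$. Hence $F$ is a polynomial of degree at most $d=2r$ in this vector. The average $f(u)$ of $F(S)$ over all sets of size $u$ is then a polynomial of degree at most $d$ in $u$. Let $w=\lfloor(t-1)/d\rfloor\ge(t-1)/(2d)$. Lagrange interpolation at $0,w,\ldots,dw$ gives
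\[
\|F([n])\|_1=\|f(n)\|_1\le\eps\sum_{i=0}^d\frac{n^d}{w^d\,i!\,(d-i)!}=\frac{\eps}{d!}\left(\frac{2n}{w}\right)^d\le\eps\left(\frac{2en}{wd}\right)^d\le\eps'.
\]
\end{IEEEproof}

\begin{thm}\label{thm:locality}
Let $0<2r<t\le n$. Every $(t,r,\eps)$ quantum LDC or quantum LCC of rate $R>0$ satisfies
\begin{equation}\label{eq:locality}
\eps\ge\frac{R^2}{36}\left(\frac{t-1}{4en}\right)^{2r}.
\end{equation}
If the decoders are classically addressed, then $\eps\ge R^2/36$.
\end{thm}

\begin{IEEEproof}
Let $\eps'\ge\eps$ bound the error against the adversaries used below. In general, we can take \eqref{eq:epsprime}. If the decoders are classically addressed, these adversaries are $(r+1)$-attacks and we can take $\eps'=\eps$. It suffices to show that $\eps'\ge R^2/36$.

\textbf{Case 1: an LDC.} Let the first message qubit form a Bell pair with a reference qubit in $W$. The adversary runs the decoder for this qubit, with its own port $H'$. The honest decoder then runs with port $H$. The reference passes the Bell test with $H'$ with probability at least $1-\eps$, by Definition \ref{def:local} for the trivial attack. It passes the test with $H$ with probability at least $1-\eps'$. The product of the two Bell projectors has norm $1/2$, so their sum has norm $3/2$. Thus $\eps+\eps'\ge1/2$ and $\eps'\ge1/4$.

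\textbf{Case 2: an LCC.} Let the message be maximally entangled with a reference in $W$, and fix $j$. Denote by $\rho[H]$ the pure encoded state in which the content of node $j$ has been moved to a register $H$ and replaced by $\ket0$. Definition \ref{def:local}, applied to two $1$-attacks, gives the following up to distance $\eps$.
\begin{enumerate}[(a)]
\item Resetting node $j$ and running the decoder with port $H$ produces $\rho[H]$.
\item Running the decoder with port $H$ on $\rho[H']$ produces $\rho[H]\otimes(\sigma_{\omega,j})_{H'}$.
\end{enumerate}
Let the adversary reset node $j$ and run the decoder with port $H'$. By (a) and (b), the real experiment ends within $2\eps$ of $\rho[H]\otimes(\sigma_{\omega,j})_{H'}$. In the ideal experiment, the adversary's decoder is applied to $\rho[H]$, so the final state is within $\eps$ of $\rho[H']\otimes(\sigma_{\omega,j})_{H}$. Discarding $H'$, we find that $\rho[H]$ is within $\eps'+3\eps\le4\eps'$ of a state in which $H$ is uncorrelated with everything else.

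Let $1-x_{\omega,j}$ be the largest eigenvalue of the marginal of node $j$ in the encoded state. It bounds the fidelity of $\rho[H]$ with any such product state. Hence $\Ee_\omega x_{\omega,j}\le4\eps'$. The entropy of node $j$ is at most $H_2(x_{\omega,j})+s\,x_{\omega,j}\le3s\sqrt{x_{\omega,j}}$, while all nodes together have entropy $k$. Subadditivity and concavity give $k\le3ns\sqrt{4\eps'}$, that is, $R\le6\sqrt{\eps'}$.
\end{IEEEproof}

In particular, $R=\Omega(1)$, $t=\Omega(n)$, and $\eps=n^{-\Omega(1)}$ force $r=\Omega(\log n)$. The proof also explains why coherent addresses must be denied to the adversary.

For the rate, the known entropic proof of the quantum Singleton bound applies; see \cite{GHW}. We include it for completeness.

\begin{prop}\label{prop:rate}
If $2t\le n$ and $\eps\le1/2$, then the rate $R$ of a $(t,r,\eps)$ quantum LDC satisfies
\[
R\,\bigl(1-H_2(\eps)-\eps\log3\bigr)\le1-\frac{2t}{n}.
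\]
\end{prop}

\begin{IEEEproof}
Let $c=1-H_2(\eps)-\eps\log3$, and let $\mathsf S$ denote the von Neumann entropy. Entangle the message maximally with a reference $F=F_1\cdots F_k$. Split the nodes into sets $A,B,C$ with $|A|=|B|=t$.

After $A$ is erased, a decoder turns $BC$ into a qubit that passes the Bell test with $F_i$ with probability at least $1-\eps$. Twirling this pair and using data processing gives $\mathsf S(F_i|BC)\le-c$. By subadditivity, $\mathsf S(F|BC)\le-kc$. Likewise, $\mathsf S(F|AC)\le-kc$. Weak monotonicity now yields
\[
0\le\mathsf S(F|BC)+\mathsf S(F|A)\le\mathsf S(F|BC)+\mathsf S(F|AC)+2s|C|\le-2kc+2s(n-2t).
\]
\end{IEEEproof}

\section{Constructions of Optimal Quantum Locally Correctable and Decodable Codes}\label{sec:codes}

Throughout this section, we fix $0<\delta<1/2$, $0<R<1-2\delta$, and $a>0$. Implied constants depend only on these numbers, and $n$ is sufficiently large. We set
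\[
\eta=\frac{1-2\delta-R}{6},\qquad\theta=\delta+\eta,\qquad\eps_0=\frac{n^{-2a}}{49},\qquad\lambda=\left\lceil\log\frac{6n^2}{\eps_0^2}\right\rceil=O(\log n).
\]
A \emph{key} is a string $\kappa\in\{0,1\}^\lambda$. We first attach a block code to each key. We then hide the key, and finally combine the two parts.

\subsection{Block Codes Indexed by a Key}

In this subsection, each node has $\ell$ qubits, where $2/\eta\le\ell\le n$. Choose $m=\Theta(\log n)$ such that $n(e^{-2\eta^2m}+2^{-m})\le\eps_0/2$. Fix a partition of $[n]$ into intervals $J_u$ whose sizes lie between $m$ and $2m$.

A \emph{layout} is a partition of $[n]$ into \emph{blocks} $\Gamma_u$ with $|\Gamma_u|=|J_u|$, together with a qubit stabilizer code on each block that has $\lceil(2\theta+\eta)\ell|\Gamma_u|\rceil$ independent generators. A \emph{pattern} is a pair $(S,P)$, where $|S|\le\delta n$ and $P$ is a Pauli operator supported on the nodes in $S$. The pattern is \emph{good} for a layout if the following hold for every block $\Gamma$.
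\begin{itemize}
\item $|S\cap\Gamma|\le\theta|\Gamma|$.
\item Among the Pauli operators on $\Gamma$ that touch at most $\theta|\Gamma|$ nodes, the restriction of $P$ is the only one with its syndrome.
\end{itemize}

\begin{lem}\label{lem:layout}
One can assign a layout to each key so that every pattern is good for all but a fraction $\eps_0$ of the keys.
\end{lem}

\begin{IEEEproof}
Fix a pattern and choose the partition and the stabilizer codes uniformly at random. For a given block, the first condition fails with probability at most $e^{-2\eta^2m}$. There are at most $2^{|\Gamma|}4^{\theta\ell|\Gamma|}$ competing Pauli operators on the block. Each has the same syndrome as $P$ with probability at most $2^{-(2\theta+\eta)\ell|\Gamma|}$. So one of them does with probability at most $2^{(1-\eta\ell)|\Gamma|}\le2^{-m}$. The pattern is therefore bad with probability at most $\eps_0/2$.

Choose the $2^\lambda$ layouts independently. A fixed pattern is bad for more than a fraction $\eps_0$ of them with probability at most $\exp(-2^{\lambda-1}\eps_0^2)\le e^{-3n^2}$. There are at most $2^n4^{n\ell}\le2^{3n^2}$ patterns, so a union bound completes the proof.
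\end{IEEEproof}

\subsection{Hiding the Key}

We need the following kind of secret sharing. The shares are classical, and a quantum algorithm accesses a string $y$ of shares through the XOR query $\ket{j,z}\mapsto\ket{j,z\oplus y_j}$.

\begin{defn}\label{def:vault}
An \emph{$(N,b,t,r,\eps)$ vault} assigns to each key $\kappa$ a random string $y^\kappa$ of $N$ symbols of $b$ bits. It comes with a quantum algorithm, the \emph{reader}, that makes $r$ XOR queries. We require the following.
\begin{enumerate}[(V1)]
\item There is a random string $y^*$ such that $\Pr(y^\kappa_S=v)\le4\Pr(y^*_S=v)$ for all $\kappa$, all $|S|\le t$, and all $v$.
\item For all $\kappa$, all $|S|\le t$, all $z$, and all possible values $v$ of $y^\kappa_S$, the reader on input $y^\kappa[S\gets z]$ outputs $\kappa$ with probability at least $1-\eps$, conditionally on $y^\kappa_S=v$.
\item Strings that can occur for two distinct keys differ in more than $t$ symbols.
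\end{enumerate}
\end{defn}

Our first vault rests on two facts about Gaussian vectors. The first says that such a vector is almost determined by the order of its entries. We write $x^\uparrow$ for the increasing rearrangement of $x$.

\begin{lem}\label{lem:sort}
If $x\in\Rr^B$ is standard Gaussian and $\mu=\Ee\,x^\uparrow$, then $\Ee\|x^\uparrow-\mu\|^2=O(\sqrt B)$ and $\|\mu\|^2=B-O(\sqrt B)$.
\end{lem}

\begin{IEEEproof}
Let $y$ be an independent copy of $x$, and let $N_x(u)$ count the entries of $x$ below $u$. Let $\Phi$ be the Gaussian distribution function. Since $(u-v)^2\le2\,\bigl|u|u|-v|v|\bigr|$ for all real $u,v$,
\[
\Ee\|x^\uparrow-\mu\|^2=\tfrac12\Ee\|x^\uparrow-y^\uparrow\|^2\le\int_\Rr2|u|\;\Ee|N_x(u)-N_y(u)|\,du\le\int_\Rr2|u|\sqrt{2B\,\Phi(u)(1-\Phi(u))}\,du=O(\sqrt B).
\]
The second claim follows from $\Ee\|x^\uparrow\|^2=B$.
\end{IEEEproof}

The second fact is a standard uncertainty principle for random rotations. Let $B=g^2$ and $M=N_0B$. We split the coordinates of $\Rr^M$ into $N_0$ \emph{segments} of length $B$.

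\begin{lem}\label{lem:uncertainty}
Let $g$ be sufficiently large and let $t\le N_0/g$. There is an orthogonal $M\times M$ matrix $U$ such that every submatrix formed by at most $t$ segments of rows and at most $t$ segments of columns has operator norm at most $g^{-1/3}$.
\end{lem}

\begin{IEEEproof}
There are at most $2^{N_0}\le2^{M/g}$ sets of $t$ segments. For each of them, the unit sphere of the corresponding coordinate subspace has a $1/4$-net with at most $9^{M/g}$ points. For fixed unit vectors $u,v$ and a Haar random $U$, the spherical cap bound gives $\Pr(\langle u,Uv\rangle>\sqrt{12/g})\le e^{-6M/g}$. Since $18^2<e^6$, some $U$ avoids this event for all pairs of net points. Each submatrix then has norm at most $2\sqrt{12/g}\le g^{-1/3}$.
\end{IEEEproof}

The next proposition is the core of the construction.

\begin{prop}\label{prop:chain}
Let $g$ and $t$ be integers with $\log^3n\le g\le n^{1/6}$ and $\sqrt n\le t\le n$. There exists a $(2g^2t,\,g^3,\,t,\,r,\,\eps_0/3)$ vault with $r=O\bigl((\log n/\log g)^2\bigr)$.
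\end{prop}

\begin{IEEEproof}
Let $N_0=2^\nu$ satisfy $gt\le N_0<2gt$, and index the segments by $\Ff_2^\nu$. Take $U$ from Lemma \ref{lem:uncertainty}. Put $\rho=g^{-1/3}$ and $L=\lceil6\log n/\log g\rceil$, so that $\rho^L\le n^{-2}$ and $L\le\log n$.

Let $\Sg$ be the symmetric group on $B$ letters. We view an element of $\Sg^{N_0}$ as a block diagonal permutation matrix on $\Rr^M$. For $x\in\Rr^M$ with distinct entries, let $\pi(x)\in\Sg^{N_0}$ be such that $\pi(x)^{-1}x$ increases along each segment. For $w\in\Ff_2^\nu$, let $Z_w$ multiply segment $i$ by $(-1)^{w\cdot i}$. This matrix commutes with $\Sg^{N_0}$.

\textbf{Step 1: the string.} To store $w\in\Ff_2^\nu$, draw independent standard Gaussian vectors $X_1,\ldots,X_L\in\Rr^M$. Put $Y_j=UX_j$ for $j<L$ and $Y_L=Z_wUX_L$. The \emph{chain} for $w$ consists of the tables
\[
T_0=\pi(X_1),\qquad T_j=\pi(X_{j+1})\,\pi(Y_j)^{-1}\quad(0<j<L),\qquad T_L=\pi(Y_L)^{-1}.
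\]
Each table has $N_0$ entries from $\Sg$, and each entry fits into $g^3$ bits. Since $\nu\ge\frac12\log n$, a key can be cut into $c=O(1)$ pieces of $\nu$ bits. We store the pieces in independent chains. There are $c(L+1)N_0\le2g^2t$ entries, and we pad the string with zeros.

Let $\bar\mu\in\Rr^M$ equal $\mu$ on each segment. Put $u_j=\pi(X_j)\bar\mu$ and $v_j=\pi(Y_j)\bar\mu$. Let $D$ be the sum, over all chains and all $j$, of
\[
\frac{\|X_j-u_j\|+\|Y_j-v_j\|}{\|\bar\mu\|}.
\]
Lemma \ref{lem:sort} gives $\Ee D=O(L/\sqrt g)$. We define $y^\kappa$ by conditioning on the event $D\le2\,\Ee D$, which has probability at least $1/2$.

\textbf{Step 2: reading.} By construction,
\[
T_0\bar\mu=u_1,\qquad T_jv_j=u_{j+1}\quad(0<j<L),\qquad T_LZ_wv_L=Z_w\bar\mu.
\]
The norms $\|Uu_j-v_j\|$ for $j<L$, together with $\|Uu_L-Z_wv_L\|$, sum to at most $D\|\bar\mu\|$.

Interpret every symbol as some element of $\Sg$. After $t$ symbols are overwritten, each table becomes a permutation matrix $T'_j$ that differs from $T_j$ on at most a fraction $1/g$ of the segments. Each of the vectors $\bar\mu$, $v_j$, and $Z_wv_L$ has norm $\|\mu\|$ on every segment. So $T'_j-T_j$ maps it to a vector of norm at most $2\|\bar\mu\|/\sqrt g$. The triangle inequality gives
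\begin{equation}\label{eq:read}
\bigl\|T'_LU\,T'_{L-1}U\cdots T'_1U\,T'_0\bar\mu-Z_w\bar\mu\bigr\|\le\left(D+\frac{2(L+1)}{\sqrt g}\right)\|\bar\mu\|=O\!\left(\frac L{\sqrt g}\right)\|\bar\mu\|.
\end{equation}

The reader prepares $\bar\mu/\|\bar\mu\|$ as a state in $\mathbb C^{N_0}\otimes\mathbb C^B$ and applies the product in \eqref{eq:read}. Each $T'_j$ costs two queries, one to load the entry addressed by the first register and one to erase it. The vectors $Z_w\bar\mu$ are pairwise orthogonal. Hence a measurement returns $w$ except with probability $O(L^2/g)\le g^{-1/4}$. The majority of $J$ runs fails with probability at most $2^Jg^{-J/8}$, which is below $\eps_0/(3c)$ for some $J=O(L)$.

Thus $O(L^2)$ queries recover $\kappa$, with error at most $\eps_0/3$, from every string within distance $t$ of a possible value of $y^\kappa$. This proves (V2) and (V3).

\textbf{Step 3: secrecy.} Consider one chain before the conditioning. For $0\le j\le L$, fix a set $S_j$ of at most $t$ segments and a value $\tau_j\in\Sg^{S_j}$. We bound the probability that $T_j$ restricts to $\tau_j$ for every $j$. Define
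\[
\alpha_j=\pi(X_j)|_{S_{j-1}}\quad\mbox{and}\quad\beta_j=\pi(Y_j)|_{S_j}.
\]
Each $\alpha_j$ and each $\beta_j$ is uniformly distributed, and the $L$ pairs $(\alpha_j,\beta_j)$ are independent. Our event is
\begin{equation}\label{eq:event}
\alpha_1=\tau_0,\qquad\alpha_{j+1}=\tau_j\beta_j\quad(0<j<L),\qquad\beta_L=\tau_L^{-1}.
\end{equation}
Let $f_1$ be $|\Sg|^{|S_0|}$ times the indicator of $\tau_0$. Define recursively
\[
h_j(\beta)=\Ee[f_j(\alpha_j)\mid\beta_j=\beta]\quad\mbox{and}\quad f_{j+1}(\alpha)=h_j(\tau_j^{-1}\alpha).
\]
By independence and induction on $j$, the probability that $\beta_j=\beta$ and that the constraints on $\alpha_1,\ldots,\alpha_j$ in \eqref{eq:event} hold is $|\Sg|^{-(|S_0|+\cdots+|S_j|)}h_j(\beta)$. Therefore the probability of \eqref{eq:event} is $h_L(\tau_L^{-1})$ times the probability that uniformly random tables restrict to $\tau_0,\ldots,\tau_L$.

Now $\alpha_j$ is a function of $X_j|_{S_{j-1}}$, and $\beta_j$ is a function of $Y_j|_{S_j}$. Up to signs, the cross-covariance of these two Gaussian vectors is a submatrix of $U$ of norm at most $\rho$. Put $p_j=1+\rho^{L-2j}$ and take all norms with respect to the uniform probability measure. Proposition \ref{prop:nelson} and Jensen's inequality give $\|h_j\|_{p_j}\le\|f_j\|_{p_{j-1}}$. Also, $f_{j+1}$ is a translate of $h_j$ and has the same norms. Hence $\|h_L\|_{p_L}\le\|f_1\|_{p_0}$. With $\Lambda=|\Sg|^t\le2^{g^3t}\le2^{n^{3/2}}$, we get
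\[
\max h_L\le\Lambda^{1/p_L}\|h_L\|_{p_L}\le\Lambda^{1/p_L}\Lambda^{1-1/p_0}\le\Lambda^{2\rho^L}\le2^{2/\sqrt n}.
\]
Over the $c$ independent chains, these factors multiply to at most $2$. The conditioning in Step 1 costs another factor of at most $2$. So (V1) holds when $y^*$ consists of uniformly random tables with the same padding.
\end{IEEEproof}

The vault in Proposition \ref{prop:chain} tolerates only a fraction $1/(2g^2)$ of corrupted symbols. The next lemma raises this fraction to $\delta$, and it can also shorten the symbols. It uses the manipulation detection code of \cite{CDFPW} and the list decoding idea of \cite{CDDFS}.

\begin{lem}\label{lem:spread}
There is a constant $C=C(\delta)$ with the following property. Suppose that an $(N,b,t,r,\eps)$ vault exists, with $1\le t\le N$. Let $N'$ and $\Delta$ be positive integers such that $\Delta\ge C\bigl(\log(2N/t)+N'/t\bigr)$. Then an $(N',\,b',\,\lfloor\delta N'\rfloor,\,2\Delta r,\,\eps+\eps_0/3)$ vault exists with
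\[
b'\le C\,\frac N{N'}\left(b+\Delta+\log\frac N{\eps_0}\right).
\]
\end{lem}

\begin{IEEEproof}
Let $\zeta=(1/2-\delta)/4$ and $\vartheta=\delta+2\zeta$. We call the symbols $x_1,\ldots,x_N$ of the given vault \emph{items}. We split each item into $\Delta$ shares and scatter the shares over $N'$ positions.

\textbf{Step 1: sharing.} Let $w=b+\Delta+\lceil\log(6N/\eps_0)\rceil$ and $f=\lceil3w/(\zeta\Delta)\rceil$. Put $k_1=\lceil(\vartheta+\zeta)\Delta\rceil$ and $k_2=\lceil\zeta\Delta\rceil$. We need a $(k_1+k_2)\times\Delta$ matrix over $\Ff_{2^f}$ with two properties.
\begin{enumerate}[(a)]
\item Any $\lfloor\vartheta\Delta\rfloor$ columns of its first $k_1$ rows are linearly independent.
\item Every nontrivial combination of its rows has weight greater than $\vartheta\Delta$.
\end{enumerate}
A random matrix violates (a) with probability at most $2^\Delta2^{f(\vartheta\Delta-k_1)}$, and (b) with probability at most $2^\Delta2^{f(k_1+k_2-(1-\vartheta)\Delta)}$. Both are at most $2^{\Delta-f\zeta\Delta}\le2^{-2\Delta}$ once $\zeta\Delta\ge2$. So such a matrix exists.

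Regard an item $x$ as an element of $\Ff_{2^w}$, choose $\xi\in\Ff_{2^w}$ uniformly, and form the triple $(x,\xi,\xi^3+x\xi)$. Triples of this form are called \emph{valid}. Write the triple into the first $3w$ bits of a vector in $\Ff_{2^f}^{k_2}$, prepend $k_1$ uniform field elements, and multiply by the matrix. The entries of the resulting codeword are the shares. By (a), any set of at most $\vartheta\Delta$ shares is uniform and independent of $(x,\xi)$. Different items are shared independently.

To read an item, list the codewords within distance $\vartheta\Delta$ of the received shares. Output $x$ from the first one whose triple is valid, or $0$ if there is none.

Suppose that $\xi$ is uniform and that a fixed error of weight at most $\vartheta\Delta$ is added to the shares. The true codeword is on the list. By (b), each error support accounts for at most one codeword, so the list has at most $2^\Delta$ members. Their triples differ from the true one by fixed offsets $(d_1,d_2,d_3)$. Such a triple is valid only if
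\[
d_2\xi^2+(d_2^2+d_1)\xi+d_2^3+(x+d_1)d_2+d_3=0.
\]
For $d_1\ne0$, this equation has at most two solutions. The item is therefore misread with probability at most $2^{\Delta+1-w}\le\eps_0/(3N)$.

\textbf{Step 2: scattering.} Assign each share to a uniformly random position in $[N']$. A set of positions \emph{exposes} an item if it receives more than $\vartheta\Delta$ of its shares. By Hoeffding's inequality, the probability that some set of at most $(\delta+\zeta)N'$ positions exposes $t$ items is at most
\[
2^{N'}(eN/t)^te^{-2\zeta^2\Delta t}<1.
\]
Fix an assignment for which this does not happen.

Let $Z$ be the set of positions that receive more than $N\Delta/(\zeta N')$ shares, so that $|Z|\le\zeta N'$. The shares assigned to $Z$ are discarded and are always read as zero. Every other position stores at most $fN\Delta/(\zeta N')$ bits, which gives the bound on $b'$. The new reader runs the old one. It simulates a query by loading $\Delta$ shares, computing the item, and unloading the shares.

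\textbf{Step 3: verification.} Let $|S|\le\delta N'$, and let $I$ be the set of items exposed by $S\cup Z$. Then $|I|\le t$. The distribution of the shares in $S$ depends on the items only through $x_I$. Hence (V1) is inherited, with $y^*$ obtained by sharing the old comparison string.

For (V2), condition on $x_I$, on all shares of the items in $I$, and on all shares assigned to $S\cup Z$. This refines the conditioning on $y_S$. Under it, the items have their original distribution given $x_I$. Once $S$ is overwritten by $z$, the values read for the items in $I$ form a fixed string $z'$. Every other item suffers a fixed error of weight at most $\vartheta\Delta$, and its $\xi$ is still uniform given the items. By Step 1, the old reader is run on $x[I\gets z']$ except with probability $\eps_0/3$. Now (V2) for the old vault applies.

Finally, suppose that two new strings agree outside $S$. By (b), their items agree outside $I$, so their keys are equal. This is (V3).
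\end{IEEEproof}

\begin{cor}\label{cor:vault}
There exist $(n,b,\lfloor\delta n\rfloor,r,\eps_0)$ vaults with the following parameters.
\begin{enumerate}
\item $b=O(g^5)$ and $r=O(\log^2n/\log g)$, for any integer $g$ with $\log^3n\le g\le n^{1/6}$.
\item $b=O(1)$ and $r=O(\log^{17}n)$.
\end{enumerate}
\end{cor}

\begin{IEEEproof}
Apply Lemma \ref{lem:spread} to Proposition \ref{prop:chain} with $N'=t$ and $\Delta=\Theta(\log g)$. This gives a vault with parameters
\[
\bigl(t,\ O(g^5),\ \lfloor\delta t\rfloor,\ O(\log^2n/\log g),\ 2\eps_0/3\bigr).
\]
The first claim is the case $t=n$. For the second, take $g=\lceil\log^3n\rceil$ and $t=\lceil n/g^5\rceil$, and apply Lemma \ref{lem:spread} once more with $N'=n$ and $\Delta=\Theta(g^5)$.
\end{IEEEproof}

\subsection{The Quantum Codes}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $0<\delta<1/2$, $0<R<1-2\delta$, and $a>0$. There is a constant $s_0$ such that the following holds for all sufficiently large $n$ and all $s_0\le s\le n$. There exists a code of rate at least $R$, with $n$ nodes of $s$ qubits, that is both a $(\lfloor\delta n\rfloor,r,n^{-a})$ quantum LCC and a $(\lfloor\delta n\rfloor,r,n^{-a})$ quantum LDC, where
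\[
r=O(\log^{17}n)\ \mbox{ in general}\quad\mbox{and}\quad r=O\!\left(\frac{\log^2n}{\log s}\right)\ \mbox{ if } s\ge\log^{19}n.
\]
There also exists a subspace code that is a quantum LDC with the same parameters.
\end{thm}

\begin{IEEEproof}
\textbf{Step 1: the encoder.} Split each node into a \emph{key part} of $b=\lfloor\eta s\rfloor$ qubits and a \emph{data part} of $\ell=s-b$ qubits. For large $s_0$, Lemma \ref{lem:layout} applies to the data parts, and the second vault of Corollary \ref{cor:vault} fits into the key parts. If $s\ge\log^{19}n$, we use the first vault instead, with $g=\lfloor s^{1/6}\rfloor$. Let $r_0$ be the number of queries of the reader.

The seed is $\omega=(\kappa,y)$, where $\kappa$ is uniform and $y$ is distributed as $y^\kappa$. Let $C_\kappa$ be the tensor product of the encoding isometries of the blocks in the layout of $\kappa$. The input to block $\Gamma_u$ consists of a fixed group of message qubits and a \emph{backup} of $y_{J_u}$. We set
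\[
V_\omega\ket\psi=\ket y\otimes C_\kappa(\ket\psi\otimes\ket y).
\]
Block $\Gamma_u$ has room for at least
\[
(1-2\theta-\eta)\ell|J_u|-1-b|J_u|\ge(1-2\delta-6\eta)s|J_u|=Rs|J_u|
\]
message qubits, so the rate is at least $R$.

By (V3), $y$ determines $\omega$, and so the $V_\omega$ have orthogonal ranges. Hence $V_p=\sum_\omega\sqrt{p(\omega)}\,V_\omega$ is an isometry for any distribution $p$ on the seeds. We analyze all these encoders at once. Point masses give the randomized code, and the true distribution of the seed gives the subspace code.

\textbf{Step 2: the decoder with a known key.} Give the decoder an extra register $E$ of $\ell$ qubits in the state $\ket0$. We extend $C_\kappa$ so that it carries the port and $E$ along unchanged. Define a second isometry $\widetilde C_\kappa$, with the same domain and codomain, as follows.
\begin{itemize}
\item To decode qubit $i$, exchange it with the port and apply $C_\kappa$.
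\item To correct node $j$, copy $y_j$ from the backup into the key part of the port and apply $C_\kappa$. Then move the data part of node $j$ into the port, and prepare the data part of node $j$ and $E$ in a maximally entangled state.
\end{itemize}
Replacing $C_\kappa$ by $\widetilde C_\kappa$ in the encoder produces the state of the ideal experiment just before the attack. The dummy state is $\sigma_{\omega,j}=\ket{y_j}\!\bra{y_j}\otimes I/2^\ell$.

If Pauli operators $P$ and $P'$ on the data parts have different syndromes in some block, then
\begin{equation}\label{eq:orth}
C_\kappa^\dagger P^\dagger P'C_\kappa=0\quad\mbox{and}\quad\widetilde C_\kappa^\dagger P^\dagger P'\widetilde C_\kappa=0.
\end{equation}
Only the second identity for correction needs an argument. If $P$ and $P'$ differ on node $j$, it holds because the data part of that node is maximally entangled with $E$. Otherwise $P^\dagger P'$ is trivial on node $j$, and the second identity reduces to the first.

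The isometries $C_\kappa$ and $\widetilde C_\kappa$ differ only in a tensor factor that involves the port, $E$, and at most two blocks. Consider the restrictions to these blocks of the operators $P$ that occur in patterns good for $\kappa$. Distinct restrictions have distinct syndromes. By \eqref{eq:orth}, they map the range of this factor to pairwise orthogonal subspaces, both for $C_\kappa$ and for $\widetilde C_\kappa$. Hence there is a unitary $G_\kappa$, acting on these blocks, the port, and $E$, such that
\begin{equation}\label{eq:G}
G_\kappa PC_\kappa=P\widetilde C_\kappa\quad\mbox{whenever $(S,P)$ is good for $\kappa$.}
\end{equation}
It can be applied with $8m$ queries, by taking the nodes out and putting them back.

\textbf{Step 3: the decoder.} An XOR query to the key parts costs two queries. Let $K$ be the unitary that runs the reader with its measurements deferred, copies the output into a key register, and runs the reader backwards. When the key parts hold a basis state $\ket{y'}$, it leaves the nodes unchanged and turns its own registers from $\ket0$ into a state $\ket{\chi_{y'}}$. The amplitude $\braket{\kappa,0|\chi_{y'}}$ equals the probability that the reader outputs $\kappa$ on $y'$. So
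\begin{equation}\label{eq:gentle}
\bigl\|\ket{\chi_{y'}}-\ket{\kappa,0}\bigr\|^2=2\Pr(\mbox{the reader does not output $\kappa$ on $y'$}).
\end{equation}
The decoder applies $K$, then $G_\kappa$ controlled on the value $\kappa$ of the key register, and then $K^{-1}$. It makes $8r_0+8m$ queries, which is within the claimed bound.

\textbf{Step 4: expanding the attack.} By enlarging $W$, we may assume that the initial state $\ket\psi$ is pure. Expand each Kraus operator as
\[
A_h=\sum_{v,z,P}\ket z\!\bra v\otimes P\otimes A_{\gamma,v},\qquad\gamma=(h,z,P).
\]
Here $\ket z\!\bra v$ acts on the key parts in $S_h$, the Pauli operator $P$ acts on the data parts in $S_h$, and $A_{\gamma,v}$ acts on $W$. Abbreviate $A_{\gamma,y}=A_{\gamma,y_{S_h}}$ and $y^\gamma=y[S_h\gets z]$.

In the identity $\sum_hA_h^\dagger A_h=I$, take the diagonal entry at $y$ on the key parts and the normalized trace on the data parts. This gives $\sum_\gamma A_{\gamma,y}^\dagger A_{\gamma,y}=I$ for every string $y$. Therefore
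\[
w(\gamma\mid y)=\|A_{\gamma,y}\ket\psi\|^2
\]
is a probability distribution on $\gamma$, and its value at $\gamma$ depends on $y$ only through $y_{S_h}$.

Draw $\omega$ from $p$ and then $\gamma$ from $w(\cdot\mid y)$. Call $(\omega,\gamma)$ \emph{good} if $(S_h,P)$ is good for $\kappa$. Let $\beta_p$ be the probability that $(\omega,\gamma)$ is not good, and let $\phi_p$ be the probability that the reader fails to output $\kappa$ on $y^\gamma$. For the true distribution $p$ of the seed, we claim that
\begin{equation}\label{eq:classical}
\beta_p\le4\eps_0\quad\mbox{and}\quad\phi_p\le\eps_0.
\end{equation}
Indeed, (V1) gives $\Pr(\kappa,\gamma)\le4\cdot2^{-\lambda}\,\Ee\,w(\gamma\mid y^*)$. The last factor is a probability distribution on $\gamma$ that does not involve $\kappa$, so Lemma \ref{lem:layout} gives the first bound. Given $\kappa$, $\gamma$, and $y_{S_h}=v$, the string $y$ is distributed as $y^\kappa$ conditioned on $y^\kappa_{S_h}=v$. So (V2) gives the second bound.

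\textbf{Step 5: the error.} Record $h$ in a new register. After the attack, the state of the real experiment is the unit vector
\[
\Psi=\sum_{\omega,\gamma}\sqrt{p(\omega)}\,\Psi_{\omega,\gamma},\qquad\Psi_{\omega,\gamma}=\ket h\otimes\ket{y^\gamma}\otimes PC_\kappa\bigl(A_{\gamma,y}\ket\psi\otimes\ket y\bigr).
\]
The final state $\widetilde\Psi$ of the ideal experiment is the same sum with $\widetilde C_\kappa$ in place of $C_\kappa$. Both $\Psi_{\omega,\gamma}$ and $\widetilde\Psi_{\omega,\gamma}$ have squared norm $w(\gamma\mid y)$.

In either sum, a good term $(\omega,\gamma)$ is orthogonal to every other term $(\omega',\gamma')$. This is clear unless $h=h'$ and $y^\gamma=(y')^{\gamma'}$. In that case $z=z'$, and $y$ and $y'$ agree outside $S_h$, so $\kappa=\kappa'$ by (V3). If $P\ne P'$, then their syndromes differ, because both are supported on $S_h$ and $(S_h,P)$ is good. Then \eqref{eq:orth} applies. If $P=P'$, then $y\ne y'$ and the two backups are orthogonal.

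Let $\Psi_{\rm g}$ and $\widetilde\Psi_{\rm g}$ be the sums of the good terms. By this orthogonality,
\[
\|\Psi-\Psi_{\rm g}\|=\|\widetilde\Psi-\widetilde\Psi_{\rm g}\|=\sqrt{\beta_p}.
\]
By orthogonality and \eqref{eq:gentle}, the vector $K(\Psi_{\rm g}\otimes\ket0)$ is within $\sqrt{2\phi_p}$ of
\[
\sum_{(\omega,\gamma)\ {\rm good}}\sqrt{p(\omega)}\,\Psi_{\omega,\gamma}\otimes\ket{\kappa,0}.
\]
By \eqref{eq:G}, the controlled $G_\kappa$ replaces each $\Psi_{\omega,\gamma}$ in this sum by $\widetilde\Psi_{\omega,\gamma}$. For the same reason as before, the result is within $\sqrt{2\phi_p}$ of $K(\widetilde\Psi_{\rm g}\otimes\ket0)$. After $K^{-1}$, the state of the real experiment is therefore within
\begin{equation}\label{eq:final}
2\sqrt{\beta_p}+2\sqrt{2\phi_p}
\end{equation}
of $\widetilde\Psi\otimes\ket0$. This also bounds the trace distance after any registers are discarded.

For the subspace code, \eqref{eq:classical} bounds \eqref{eq:final} by $(4+2\sqrt2)\sqrt{\eps_0}<n^{-a}$. For the randomized code, we average \eqref{eq:final} over the point masses. Since $\beta_p$ and $\phi_p$ are linear in $p$ and the square root is concave, the same bound holds.
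\end{IEEEproof}

For $s=n^{\Omega(1)}$, Theorem \ref{thm:main} meets both bounds of Section \ref{sec:bound}. The supremum of the achievable rates is $1-2\delta$, and the least locality at each positive rate below it is $\Theta(\log n)$. At the other extreme, the construction gives codes on single qubits.

\begin{cor}\label{cor:qubit}
For every $0<R<1$ and $a>0$, there is a $\delta'>0$ such that the following holds for all sufficiently large $n$. There exists a code of rate at least $R$ on $n$ qubits that is both a $(\lfloor\delta'n\rfloor,O(\log^{17}n),n^{-a})$ quantum LCC and a quantum LDC with these parameters. There also exists a subspace code that is such a quantum LDC.
\end{cor}

\begin{IEEEproof}
Choose $R'$ and $\delta>0$ with $R<R'<1-2\delta$. Apply Theorem \ref{thm:main} with rate $R'$, exponent $a+1$, node size $s_0$, and length $\lfloor n/s_0\rfloor$. Treat each qubit as a separate node, and pad with qubits in the state $\ket0$. With $\delta'=\delta/(2s_0)$, an attack on $\delta'n$ qubits is an admissible attack on the original nodes. A query to an original node costs $s_0$ queries to qubits. To correct a single qubit, let $\widetilde C_\kappa$ copy or move only that qubit. Then \eqref{eq:orth} and the rest of the proof are unchanged.
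\end{IEEEproof}

\section{Concluding remarks}\label{sec:con}

No-cloning forbids local correction and local decoding when the decoder is exact or classically addressed. We have shown that both tasks are possible with coherent queries and a small error, at no asymptotic cost in rate. For large nodes and inverse-polynomial error, the optimal locality is $\Theta(\log n)$. The following questions remain open.
\begin{itemize}
\item What is the optimal locality for qubits? We have not tried to reduce the exponent $17$, and the lower bound is $\Omega(\log n)$.
\item Is locality $\Omega(\log n)$ necessary for constant error? In that regime, \eqref{eq:locality} gives only a constant.
\item Our local correction uses a randomized encoder, whose key parts are classical. Can a subspace code be locally correctable as well as locally decodable?
\item Can the codes be made explicit, with decoders that run in polylogarithmic time?
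\end{itemize}

\end{document}
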